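\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\coker}{coker}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bG}{\mathbb{G}}
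\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\fin}{\mathrm{fin}}

\title{Regularity of dualizing modules for cochains on spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the dualizing module of the mod $p$ cochains on any space with Noetherian mod $p$ cohomology has Castelnuovo--Mumford regularity zero, and we compute its local cohomology in the extremal degrees. This proves Benson's regularity conjecture for every such space that satisfies Gorenstein duality, extending the theorem of Symonds. It also disproves Benson's strong regularity conjecture for finite groups at every prime; at the prime $2$ the counterexample has order $256$, the smallest possible. Finally, we show that the regularity conjecture fails for finite group schemes.
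\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

Let $G$ be a finite group and let $k=\F_p$. The local cohomology of the ring $H^*(G,k)$ at its maximal ideal $\fm$ forms the $E_2$-page of a spectral sequence
\[
H^{i,j}_{\fm}(H^*(G,k)) \Longrightarrow H_{-i-j}(G,k),
\]
due to Greenlees \cite{Gr}, which reflects a duality of the ring spectrum $C^*(BG,k)$ \cite{DGI}. Barthel, Heard, and Valenzuela \cite{BHV} established such a duality for every Noetherian $\bE_\infty$-ring spectrum with a Gorenstein normalization, by computing the local cohomology of the relative dualizing module. Results of this kind determine the abutment. However, it is the $E_2$-page that governs the depth of the coefficient ring and the degrees of its generators and relations.

Benson \cite{Be} made two conjectures about this page, known as the regularity conjecture and the strong regularity conjecture. Write $r$ for the $p$-rank of $G$.
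\begin{enumerate}
\item[(R)] The group $H^{i,j}_{\fm}(H^*(G,k))$ vanishes whenever $i+j>0$.
\item[(SR)] In addition, $H^{i,-i}_{\fm}(H^*(G,k))$ vanishes for all $i<r$.
\end{enumerate}
Symonds \cite{Sy} proved (R), together with its analogue for compact Lie groups. His argument applies Duflot's filtration \cite{Du} to the manifold $U(n)/G$, so it uses both a faithful representation and a smooth structure. Green and King \cite{GK} verified (SR) for all groups of order less than $256$, and to our knowledge it has remained open in general. A related conjecture of Carlson on the depth of $H^*(G,k)$ was recently refuted in \cite{DDSWY}.

This leaves three questions. Does (R) hold for all spaces whose cochains satisfy Gorenstein duality, where there may be neither a manifold nor a representation to work with? Is (SR) true? And does (R) hold for finite group schemes, the other main class of examples in \cite{BHV}? In this paper we answer all three.

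\subsection{Main results}

Let $X$ be a space such that $H^*(X,k)$ is Noetherian, and let $\fm$ be the ideal of elements of positive degree. The \emph{dualizing module} $\omega_X$ is the $k$-linear dual of the local cohomology spectrum $\Gamma_{\fm}C^*(X,k)$. If $C^*(X,k)$ has a Gorenstein normalization, then $\omega_X$ is a shift of the relative dualizing module studied in \cite{BHV}. Recall that the regularity of a graded module $N$ is
\[
\reg N=\sup\{\,i+j \mid H^{i,j}_{\fm}(N)\neq 0\,\}.
\]

The role of the elementary abelian subgroups of $G$ is played by the objects of Rector's category $\cR(X)$, which are the finite maps $BE\to X$ from classifying spaces of elementary abelian $p$-groups. Consider its full subcategory on the objects of rank at least $j-1$. We call a connected component of this subcategory a \emph{$j$-island} if the largest rank occurring in it is exactly $j$.

\begin{thm*}[Theorem~\ref{thm:main}]
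If $X$ is a nonempty space with Noetherian mod $p$ cohomology, then $\reg H^*(\omega_X)=0$. Moreover, for every $j\geq 0$ the vector space $H^{j,-j}_{\fm}(H^*(\omega_X))$ has a basis indexed by the $j$-islands of $X$.
\end{thm*}

There is no hypothesis on the fundamental group of $X$, and the theorem also holds for $p$-profinite spaces. It is essential to work with the dualizing module, as the ring $H^*(X,k)$ obeys no comparable bound in general; see Remark~\ref{rem:graph}. In the Gorenstein case the two agree up to a shift, and we obtain the regularity conjecture.

\begin{cor*}[Corollary~\ref{cor:gorenstein}]
If $H^*(X,k)$ is Noetherian and $C^*(X,k)$ satisfies Gorenstein duality with shift $\nu$, then $\reg H^*(X,k)=-\nu$.
\end{cor*}

This contains the theorem of Symonds for finite groups and applies, for instance, to all $p$-compact groups. For a finite group, the second half of the main theorem turns (SR) into a statement about elementary abelian subgroups, and that statement is false.

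\begin{thm*}[Theorem~\ref{thm:strong}]
A finite group of $p$-rank $r$ satisfies \textup{(SR)} if and only if it has no $j$-island with $j<r$. For every prime $p$ there is a group of order $p^8$ that does not satisfy \textup{(SR)}.
\end{thm*}

Finally, regularity is not a formal consequence of Gorenstein duality. It fails for ring spectra that do not come from spaces.

\begin{thm*}[Theorem~\ref{thm:schemes}]
There is a constant $C$ such that, over any field $k$ of characteristic $2$ and for every $t\geq 1$, there is a unipotent finite group scheme $\bG$ of order at most $2^{Ct}$ with $\reg H^*(\bG,k)\geq 2^{2^t}-Ct$.
\end{thm*}

The proof of the main theorem has three steps.
\begin{enumerate}
\item Using Lannes' theory, we approximate $X$ by finite complexes with cells of the form $BE\times D^i$. The approximation is close enough that $\omega_X$ is the colimit of their dualizing modules.
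\item We show that each of these complexes has a finite map to some $BU(n)$, although $X$ need not have one (see the examples in \cite[Sec.~4]{BGS}). This is a variant of theorems of L\"uck and Oliver \cite{LO} and Pardon \cite{Pa}.
\item As in \cite{Sy}, we pass to a flag bundle and filter by the rank of the isotropy.
\end{enumerate}
The third step builds on two further sources. Allday, Franz, and Puppe \cite{AFP} observed that for equivariant homology the filtration by isotropy yields short exact sequences without any smoothness assumption. Cameron \cite{Ca} used Duflot's filtration to compute local cohomology modules of group cohomology rings. We note that Rector's category also underlies the study of stratification for such spaces in \cite{BCHV}.

\subsection{Notation and conventions}

We work with $\infty$-categories, and all limits, colimits, and tensor products of spaces and modules are derived. Except in Section~\ref{ssec:schemes}, we put $k=\F_p$ and omit it as the coefficients of (co)homology. For a $k$-module spectrum $M$ we write $H^n(M)=\pi_{-n}M$ and $M^\vee=\Hom_k(M,k)$. Given a map $Y\to X$, the fiber of $C^*(X)\to C^*(Y)$ is denoted $C^*(X,Y)$. We let $H_*$ be the dual of $H^*$.

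The letters $E$ and $T$ always denote finite elementary abelian $p$-groups. In $H^{i,j}_{\fm}$ the index $j$ is the internal degree, and $i+j$ is called the total degree. A finitely generated module is Cohen--Macaulay of dimension $j$ if its local cohomology is concentrated in cohomological degree $j$; the zero module is allowed. Such a module has no nonzero submodule of dimension less than $j$.

\section{Dualizing modules and \texorpdfstring{$p$}{p}-profinite spaces}

This section collects the facts about local duality and Lannes' theory that we need, and formulates the property that will be proved for all spaces with Noetherian cohomology.

\subsection{Duality at the maximal ideal}

Let $R$ be a coconnective $\bE_\infty$-algebra over $k$ such that $H^*(R)$ is a finitely generated $k$-algebra of Krull dimension $r$, and put $\fm=H^{>0}(R)$. We call an $R$-module \emph{finite} if its cohomology is finitely generated over $H^*(R)$. Let $\Gamma$ be the local cohomology functor with respect to $\fm$. As in \cite[Sec.~3.2]{BHV}, there is a natural spectral sequence
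\begin{equation}\label{eq:ss}
E_2^{i,j}=H^{i,j}_{\fm}(H^*M)\Longrightarrow H^{i+j}(\Gamma M),
\end{equation}
concentrated in the columns $0\leq i\leq r$, in which $d_s$ raises $i$ by $s$. If the columns $i>j$ vanish, then it has an edge map $H^{j,n-j}_{\fm}(H^*M)\to H^n(\Gamma M)$. We set
\[
DM=(\Gamma M)^\vee.
\]

\begin{lem}\label{lem:duality}
Let $M$ be a finite $R$-module.
\begin{enumerate}
\item The module $DM$ is finite, and there is a natural equivalence $\Gamma DM\simeq M^\vee$.
\item If $H^*M$ is Cohen--Macaulay of dimension $j$, then so is $H^*DM$, and the edge map is an isomorphism $H^{j,n-j}_{\fm}(H^*DM)\cong (H^{-n}M)^\vee$.
\item If $f$ is a composite of $r+1$ maps of $R$-modules, each of which is zero on cohomology, then $Df$ is zero on cohomology.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:ss} the module $H^*\Gamma M$ is Artinian, so its dual is finitely generated. The cofiber of $\Gamma M\to M$ is finitely built from modules on which some element of $\fm$ acts invertibly. The same is true of its dual, which is therefore annihilated by $\Gamma$. Since $H^*M$ is bounded below, $M^\vee$ is $\fm$-torsion. Thus $M^\vee\simeq\Gamma M^\vee\simeq\Gamma DM$, which proves (1).

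In (2), the spectral sequence for $M$ collapses and identifies $H^*DM$ with a shift of the dual of $H^j_{\fm}(H^*M)$. This is again Cohen--Macaulay of dimension $j$, by graded local duality over a Noether normalization of $H^*(R)$; see \cite[Thm.~3.3.10 and Sec.~3.6]{BH}. Hence the spectral sequence for $DM$ collapses as well, and the formula follows from (1).

Finally, a map that is zero on cohomology is zero on the $E_2$-page of \eqref{eq:ss}, so it raises the filtration of the abutment. As this filtration has $r+1$ steps, (3) follows.
\end{proof}

If $R\to R'$ makes $R'$ a finite $R$-module, then the ideal generated by $H^{>0}(R)$ in $H^*(R')$ has the same radical as $H^{>0}(R')$. Consequently $\Gamma$, $D$, and $H^*_{\fm}$ may be computed over either ring. We use this without further comment.

\subsection{Lannes' theory}

A space is \emph{$p$-finite} if it has finitely many components, each with finitely many nonzero homotopy groups, all of which are finite $p$-groups. A \emph{$p$-profinite space} is a pro-object $Y=\{Y_s\}$ of $p$-finite spaces, and its cochains are $C^*(Y)=\colim C^*(Y_s)$. The $p$-profinite completion functor preserves colimits and does not change cochains. We therefore work in the $\infty$-category of $p$-profinite spaces, and use the same symbol for a space and its completion. We need the following facts, for which we refer to \cite{La,Mo,Lu}.

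\begin{enumerate}
\item[(P1)] The functor $C^*$ detects equivalences. It takes colimits to limits, and pullbacks to relative tensor products.
\item[(P2)] The functor $BE\times-$ has the right adjoint $Y^{BE}=\{\Map(BE,Y_s)\}$. Evaluation induces an isomorphism $T_EH^*(Y)\cong H^*(Y^{BE})$, where $T_E$ is Lannes' functor. In particular, $\pi_0(Y^{BE})$ is the set of maps of unstable algebras $H^*(Y)\to H^*(BE)$.
\end{enumerate}
Since $T_E$ is exact and commutes with suspension, it follows that $T_EH^*(X,Y)\cong H^*(X^{BE},Y^{BE})$ and that $(-)^{BE}$ preserves finite colimits.

We call $X$ \emph{Noetherian} if $H^*(X)$ is. A map $Y\to X$ to a Noetherian space is \emph{finite} if $C^*(Y)$ is a finite $C^*(X)$-module. In that case, a map $BE\to Y$ is finite if and only if its composite to $X$ is finite. Write $X^{BE}_{\fin}\subseteq X^{BE}$ for the union of the components of finite maps.

The objects of \emph{Rector's category} $\cR(X)$ are the homotopy classes of finite maps $\phi\colon BE\to X$, and the rank of $\phi$ is the rank of $E$. The morphisms are the homomorphisms that are compatible with these classes; they are necessarily injective. This category has finitely many isomorphism classes of objects \cite{Re}. For a map $Y\to X$ and $\phi\in\cR(X)$, let $X_\phi\subseteq X^{BE}$ be the component of $\phi$ and let $Y_\phi\subseteq Y^{BE}$ be its preimage.

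\begin{enumerate}
\item[(P3)] Let $Y\to X$ be a finite map. Then $H^*(X_\phi,Y_\phi)$ is finite in each degree. For $N$ large enough, evaluation induces an injection
\[
H^*(X,Y)\longrightarrow\prod_{\phi}H^*(BE)\otimes H^{\leq N}(X_\phi,Y_\phi),
\]
where $\phi$ runs over representatives of the isomorphism classes in $\cR(X)$.
\end{enumerate}
Indeed, the corresponding statement in terms of $T_E$ holds for every finitely generated unstable module over a Noetherian unstable algebra, by Henn, Lannes, and Schwartz \cite[Sec.~I.4]{HLS} and Henn \cite[Sec.~1]{He}. We also record a form of the Hurewicz theorem.

\begin{lem}\label{lem:hurewicz}
Let $B$ be a connected $p$-profinite space and let $N\geq 0$.
\begin{enumerate}
\item Let $A\to B$ be a map such that $H^*(B,A)$ is finite in each degree. Then it factors as $A\to A'\to B$, where $A'$ is obtained from $A$ by attaching finitely many cells and $H^{\leq N}(B,A')=0$.
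\item If $\widetilde H^{\leq N}(B)=0$, then $\pi_jB=0$ for $j\leq N$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $H^j(B,A)=0$ for $j<i$, and let $F$ be the fiber of $A\to B$. By (P1) we have $C^*(\pt,F)\simeq C^*(B,A)\otimes_{C^*(B)}k$. The Tor spectral sequence for this tensor product is concentrated in total degrees at least $i$. Hence $H^j(\pt,F)=0$ for $j<i$, and $H^i(B,A)$ injects into $H^i(\pt,F)=\widetilde H^{i-1}(F)$. Applying this repeatedly with $A=\pt$ shows, under the hypothesis of (2), that $\Omega^jB$ is connected for $j\leq N$.

Moreover, every nonzero class in $H^i(B,A)$ is nonzero on some map of pairs $(D^i,S^{i-1})\to(B,A)$. For $i=0$ this is clear. For $i=1$ the class gives a nonconstant function on $\pi_0F$. For $i\geq 2$ the claim follows by induction from the pair $(F,\pt)$. Attaching such a cell to $A$ lowers the dimension of $H^i(B,A)$ by one and leaves the other degrees unchanged. This proves (1).
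\end{proof}

\subsection{Islands}

For a Noetherian $p$-profinite space $X$ we put
\[
\omega_X=DC^*(X)\qquad\text{and}\qquad\cH^{i,j}(X)=H^{i,j}_{\fm}(H^*\omega_X).
\]
Both are covariantly functorial for finite maps.

Let $\sigma_j(X)$ be the set of connected components of the full subcategory of $\cR(X)$ on the objects of rank at least $j$. Equivalently,
\begin{equation}\label{eq:sigma}
\sigma_j(X)=\colim_{\rk E\geq j}\pi_0(X^{BE}_{\fin}),
\end{equation}
where the colimit is taken over restriction along injective homomorphisms. A \emph{$j$-island} is an element of $\sigma_{j-1}(X)$ in which the largest rank of an object is $j$. The $j$-islands form a basis of the vector space
\[
L_j(X)=\operatorname{image}\Big(k[\sigma_j(X)]\longrightarrow\coker\big(k[\sigma_{j+1}(X)]\to k[\sigma_{j-1}(X)]\big)\Big),
\]
which is also functorial for finite maps. It is spanned by the classes $[\phi]$ of the objects $\phi$ of rank $j$.

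If $E$ has rank $j$, then $\cH^{j,-j}(BE)=H_0(BE)=k$ by Lemma~\ref{lem:duality}(2). For a finite map $\phi\colon BE\to X$, we let $\theta(\phi)\in\cH^{j,-j}(X)$ be the image of $1\in k$.

\begin{defn}
A Noetherian $p$-profinite space $X$ has \emph{property (Reg)} if
\begin{enumerate}
\item[(a)] $\cH^{i,j}(X)=0$ whenever $i+j>0$, and
\item[(b)] for each $j\geq 0$, the assignment $[\phi]\mapsto\theta(\phi)$ defines an isomorphism $L_j(X)\to\cH^{j,-j}(X)$.
\end{enumerate}
\end{defn}

When they exist, the isomorphisms in (b) are automatically natural for finite maps.

\section{Regularity in the presence of a normalization}

The aim of this section is to prove property (Reg) for every space with a finite map to $BU(n)$. We first reduce the problem, for an arbitrary Noetherian space, to the case of finite complexes built from the spaces $BE$.

\subsection{Approximation by elementary complexes}

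\begin{defn}
An \emph{elementary complex} over a Noetherian $p$-profinite space $X$ is an object $Y\to X$ obtained from the empty space by finitely many pushouts along maps $BE\times S^{i-1}\to BE\times D^i$ over $X$, where $i\geq0$ and $BE\times D^i\to X$ is finite.
\end{defn}

The structure map of an elementary complex is finite, by the Mayer--Vietoris sequence. Note that a natural transformation between functors that preserve finite colimits is an equivalence on all elementary complexes as soon as it is an equivalence on the finite maps $BE\to X$.

\begin{prop}\label{prop:approx}
For every Noetherian $p$-profinite space $X$ there is a sequence of elementary complexes $Y_0\to Y_1\to\cdots$ over $X$ such that, for all $i$ and $j$,
\[
\colim_s\cH^{i,j}(Y_s)\cong\cH^{i,j}(X)\qquad\text{and}\qquad\colim_s\sigma_j(Y_s)\cong\sigma_j(X).
\]
\end{prop}

\begin{proof}
Put $Y_0=\varnothing$, and suppose that $Y=Y_s$ has been constructed. Choose $N$ as in (P3). For each of the finitely many $\phi$ occurring there, use Lemma~\ref{lem:hurewicz}(1) to choose a factorization $Y_\phi\to A_\phi\to X_\phi$ with finitely many cells and $H^{\leq N}(X_\phi,A_\phi)=0$. Let $Y_{s+1}$ be the pushout of
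\[
Y\longleftarrow\coprod_\phi BE\times Y_\phi\longrightarrow\coprod_\phi BE\times A_\phi.
\]
It maps to $X$ by evaluation, and it is an elementary complex because $BE\times-$ preserves colimits. The map $H^*(X_\phi,Y_\phi)\to H^*(A_\phi,Y_\phi)$ is injective in degrees at most $N$. So (P3) shows that
\[
H^*(X,Y_s)\longrightarrow H^*(Y_{s+1},Y_s)\cong\prod_\phi H^*(BE)\otimes H^*(A_\phi,Y_\phi)
\]
is injective. Equivalently, the map $H^*(X,Y_{s+1})\to H^*(X,Y_s)$ is zero.

By Lemma~\ref{lem:duality}(3) we get $\colim_sH^*DC^*(X,Y_s)=0$. The cofiber sequences
\[
\omega_{Y_s}\longrightarrow\omega_X\longrightarrow DC^*(X,Y_s)
\]
then give $\colim_sH^*\omega_{Y_s}\cong H^*\omega_X$. Local cohomology commutes with filtered colimits, which proves the first claim.

Applying $T_E$, we see that the transition maps of the tower $H^*(X^{BE},Y_s^{BE})$ vanish too. Hence $\colim_sH_0(Y_s^{BE})\cong H_0(X^{BE})$. All these spaces have finitely many components, so $\colim_s\pi_0(Y_s^{BE})\cong\pi_0(X^{BE})$. The second claim now follows from \eqref{eq:sigma}.
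\end{proof}

Since the construction of $L_j$ from the sets $\sigma_*$ commutes with filtered colimits, we obtain:

\begin{cor}\label{cor:reduction}
If every elementary complex over $X$ has property \textup{(Reg)}, then so does $X$.
\end{cor}

\subsection{The rank filtration}

Fix an elementary abelian $p$-group $T$ of rank $n$. The finite maps $BE\to BT$ are those induced by injective homomorphisms. For each subgroup $E\leq T$ choose a complement $T_E$, so that $T=E\times T_E$. The component of the inclusion in $BT^{BE}$ is a copy of $BT$, and receives a map from $BT_E$. For $Y$ over $BT$ we define
\[
\Phi^EY=Y^{BE}\times_{BT^{BE}}BT_E.
\]
Evaluation gives a natural map $BE\times\Phi^EY\to Y$ over $BE\times BT_E=BT$. By (P1) and (P2), the functor $\Phi^E$ preserves finite colimits. For a subgroup $E'\leq T$, the space $\Phi^EBE'$ is $B(E'\cap T_E)$ if $E\leq E'$, and is empty otherwise. In particular, $\Phi^EBE$ is a point, and in this case evaluation is an equivalence.

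We now define spaces $F_jY\to Y$ by descending induction on $j$. Put $F_jY=\varnothing$ for $j>n$. For $0\leq j\leq n$, let $F_jY$ be the pushout of
\[
F_{j+1}Y\longleftarrow\coprod_{\rk E=j}BE\times\Phi^EF_{j+1}Y\longrightarrow\coprod_{\rk E=j}BE\times\Phi^EY,
\]
where $E$ runs over subgroups of $T$. Finally, put $F_{-1}Y=F_0Y$. Each $F_j$ is a functor that preserves finite colimits. The description of $\Phi^EBE'$ shows that
\begin{equation}\label{eq:cells}
F_jBE'\simeq\begin{cases}BE'&\text{if }j\leq\rk E',\\ \varnothing&\text{if }j>\rk E'.\end{cases}
\end{equation}

\begin{lem}\label{lem:filtration}
Let $Y$ be an elementary complex over $BT$. Then $F_0Y\simeq Y$, the $H^*(BT)$-module $H^*(F_jY,F_{j+1}Y)$ is finitely generated and Cohen--Macaulay of dimension $j$, and there is a natural bijection $\sigma_j(Y)\cong\pi_0F_jY$.
\end{lem}

\begin{proof}
The first claim holds for $Y=BE'$ by \eqref{eq:cells}, and hence in general. For the second, the definition of $F_jY$ gives
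\[
H^*(F_jY,F_{j+1}Y)\cong\bigoplus_{\rk E=j}H^*(BE)\otimes H^*(\Phi^EY,\Phi^EF_{j+1}Y).
\]
Each summand is an external tensor product of modules over $H^*(BE)$ and $H^*(BT_E)$. For $Y=BE'$ the second factor is $k$ if $E'=E$ and is zero otherwise. So it is finite-dimensional for every elementary complex, and the claim follows.

Finally, a finite map $BE\to Y$ with $\rk E\geq j$ induces a map $BE\simeq F_jBE\to F_jY$. This defines a natural map $\sigma_j(Y)\to\pi_0F_jY$. Both sides take finite colimits of elementary complexes to colimits of sets, the left side by \eqref{eq:sigma} and (P2). For $Y=BE'$ both sides are a point if $j\leq\rk E'$ and are empty otherwise.
\end{proof}

\begin{prop}\label{prop:torus}
Every $p$-profinite space with a finite map to $BT$ has property \textup{(Reg)}.
\end{prop}

\begin{proof}
An elementary complex over such a space is an elementary complex over $BT$. By Corollary~\ref{cor:reduction}, it thus suffices to treat an elementary complex $Y$ over $BT$. For $a\leq b$ put
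\[
N(a,b)=H^*DC^*(F_aY,F_bY),
\]
so that $H^*\omega_Y=N(0,n+1)$. By Lemmas~\ref{lem:filtration} and~\ref{lem:duality}(2), the module $N(j,j+1)$ is Cohen--Macaulay of dimension $j$. Its local cohomology vanishes in positive total degrees, because $H^*(F_jY,F_{j+1}Y)$ vanishes in negative degrees.

We claim that for $a<c<b$ the long exact sequence of the triple breaks up into short exact sequences
\begin{equation}\label{eq:ses}
0\longrightarrow N(c,b)\longrightarrow N(a,b)\longrightarrow N(a,c)\longrightarrow 0.
\end{equation}
We argue by induction on $b-a$. By the inductive hypothesis, $N(a,c)$ is an iterated extension of modules of dimension less than $c$, while $N(c,b)$ is an iterated extension of Cohen--Macaulay modules of dimension at least $c$. The latter has no nonzero submodule of dimension less than $c$. So the connecting homomorphism vanishes, which proves the claim.

It follows that $H^i_{\fm}(N(a,b))$ vanishes unless $a\leq i<b$, and that it vanishes in positive total degrees. In particular, (a) holds.

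For (b) we may assume that $0\leq j\leq n$. Consider the maps
\[
H^{j,-j}_{\fm}(N(0,n+1))\longleftarrow H^{j,-j}_{\fm}(N(j-1,n+1))\longrightarrow H^{j,-j}_{\fm}(N(j-1,j+1)).
\]
The left one is an isomorphism. This is trivial for $j\leq1$, and otherwise holds because $N(0,j-1)$ has no local cohomology in degrees $j-1$ and $j$. The right one is an isomorphism because both $H^{j,-j}_{\fm}$ and $H^{j+1,-j}_{\fm}$ vanish on $N(j+1,n+1)$.

Next, the naturality of the edge map and Lemma~\ref{lem:duality}(1) give a commutative square
\[
\begin{array}{ccc}
H^{j,-j}_{\fm}(N(j,j+1))&\longrightarrow&H^{j,-j}_{\fm}(N(j-1,j+1))\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
H_0(F_jY,F_{j+1}Y)&\longrightarrow&H_0(F_{j-1}Y,F_{j+1}Y).
\end{array}
\]
The top map is surjective by \eqref{eq:ses}, and the left map is an isomorphism by Lemma~\ref{lem:duality}(2). The right map is injective, since the spectral sequence \eqref{eq:ss} is concentrated in the columns $j-1$ and $j$ and hence degenerates. Therefore $\cH^{j,-j}(Y)$ is identified with the image of the bottom map, which is $L_j(Y)$ by Lemma~\ref{lem:filtration}.

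A finite map $\phi\colon BE\to Y$ of rank $j$ factors through $F_jY$. By the naturality of the edge map, the identification sends $\theta(\phi)$ to the class of the component containing $BE$, that is, to $[\phi]$.
\end{proof}

\subsection{Flag bundles}

\begin{prop}\label{prop:unitary}
Every $p$-profinite space $Y$ with a finite map to $BU(n)$ has property \textup{(Reg)}.
\end{prop}

\begin{proof}
Let $T\leq U(n)$ be the group of diagonal matrices of order dividing $p$, and put $Y'=Y\times_{BU(n)}BT$. The ring $H^*(BT)$ is a finitely generated free module over $H^*(BU(n))$, with a basis consisting of $1$ and elements of positive degree. By (P1),
\begin{equation}\label{eq:flag}
H^*(Y')\cong H^*(Y)\otimes_{H^*(BU(n))}H^*(BT),
\end{equation}
and $C^*(Y')$ is a free $C^*(Y)$-module on the same basis. In particular, $Y'$ is finite over both $Y$ and $BT$, so it has property (Reg) by Proposition~\ref{prop:torus}.

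Dualizing, we see that $\omega_{Y'}\to\omega_Y$ is a split surjection whose fiber is a sum of modules $\Sigma^d\omega_Y$ with $d>0$. Hence (a) holds for $Y$. As $\Sigma^d$ lowers regularity by $d$, it follows in turn that $\cH^{j,-j}(Y')\to\cH^{j,-j}(Y)$ is an isomorphism.

To prove (b), it remains to show that every object of $\cR(Y)$ lifts to $\cR(Y')$ and that $L_j(Y')\to L_j(Y)$ is an isomorphism. The homotopy classes of maps $BE\to BU(n)$ correspond to the isomorphism classes of $n$-dimensional representations of $E$ \cite{La}. By \eqref{eq:flag} and (P2), the lifts of an object $\phi\colon BE\to Y$ are therefore the orderings $(\chi_1,\dots,\chi_n)$ of the characters of the associated representation. In particular lifts exist, and we make two observations.
\begin{enumerate}
\item[(i)] If $\rk E\geq j$, then all lifts of $\phi$ have the same class in $\sigma_{j-1}(Y')$. Indeed, exchanging $\chi_a$ and $\chi_b$ does not change the restriction to $\ker(\chi_a\chi_b^{-1})$, which has rank at least $j-1$.
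\item[(ii)] Every lift of a restriction $\phi|_{E'}$ extends to a lift of $\phi$.
\end{enumerate}
Let $c\in\sigma_{j-1}(Y)$ be a component that contains an object of rank at least $j$. Since morphisms between objects of equal rank are isomorphisms, every object of $c$ maps to one of rank at least $j$. By (i) and (ii), all lifts of any given object of $c$ lie in a single component. Morphisms lift as well, so the preimage of $c$ is a single component, and the same ranks occur in it as in $c$. Thus the $j$-islands of $Y'$ and of $Y$ correspond bijectively, as required.
\end{proof}

\section{The regularity theorem}

In view of Corollary~\ref{cor:reduction} and Proposition~\ref{prop:unitary}, it remains to find a finite map from an arbitrary elementary complex to some $BU(n)$. We do this by means of a universal example, and then deduce the main theorem.

\subsection{Vector bundles on elementary complexes}

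The next lemma adapts to our setting the idea, used in \cite{LO,Pa}, that the obstructions to constructing a faithful vector bundle vanish rationally.

\begin{lem}\label{lem:universal}
For all $r,N\geq1$ there are an integer $n$ and a map of $p$-profinite spaces $Z\to BU(n)$ with the following property. For every $E$ of rank at most $r$, the preimage $Z_E\subseteq Z^{BE}$ of $BU(n)^{BE}_{\fin}$ is connected and satisfies $\pi_jZ_E=0$ for $j\leq N$.
\end{lem}

\begin{proof}
Let $\cO$ be the $\infty$-category of the spaces $BE$ with $\rk E\leq r$, and of those maps that are injective on fundamental groups. We consider presheaves of ordinary spaces on $\cO$. For $n$ divisible by $p^r$, let $\cB_n(E)$ be the classifying space of the topological groupoid of $n$-dimensional complex representations of $E$ that are isomorphic to a multiple of the regular representation. This defines a presheaf $\cB_n$, and $\cB_n(E)$ is a product of $|E|$ copies of $BU(n/|E|)$.

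Tensoring with $\C^m$ gives maps $\cB_n\to\cB_{mn}$. Let $\cB_\infty$ be the colimit along the sequence $n=p^r\,t!$. In the stable range, $\cB_n\to\cB_{mn}$ is multiplication by $m$ on homotopy groups. By Bott periodicity, $\cB_\infty(E)$ is thus simply connected with no odd homotopy groups, and for $j>0$ there is a natural isomorphism
\[
\pi_{2j}\cB_\infty(E)\cong\Q\otimes R(E),
\]
where $R(E)$ is the complex representation ring.

We claim that $\cB_\infty$ receives a map from the terminal presheaf. The obstructions to lifting such a map up the Postnikov tower lie in the higher limits $\lim^{2j+1}(\Q\otimes R(-))$ over $\cO^{\mathrm{op}}$. It suffices to show that these vanish after tensoring with $\C$. Character theory gives a natural isomorphism
\[
\C\otimes R(E)\cong\C^{\Inj(1,E)}\oplus\C^{\Inj(C_p,E)},
\]
where $\Inj$ denotes the set of injective homomorphisms. For any object $BE'$ of $\cO$ we have $\Map_{\cO}(BE',BE)\simeq\Inj(E',E)\times BE$, and $BE$ is rationally acyclic. Hence the presheaf $\C^{\Inj(E',-)}$ is the derived right Kan extension of $\C$ along the inclusion $\pt\to\cO^{\mathrm{op}}$ of the object $BE'$. Its higher limits vanish, which proves the claim.

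Next, we construct a finite cell complex $\cZ$ of representable presheaves such that every $\cZ(E)$ is $N$-connected. The category $\cO$ has finitely many objects up to equivalence, and its mapping spaces have finitely many cells in each dimension. The values of any finite cell complex therefore also have finitely many cells in each dimension, so their first nonzero homotopy groups are finitely generated. We may thus attach finitely many cells in each of the dimensions $0,1,\dots,N+1$ in turn.

Since $\cZ$ is compact, the composite $\cZ\to\pt\to\cB_\infty$ factors through some $\cB_n$. Let $Z\to BU(n)$ be the completion of the value of $\cZ\to\cB_n$ at the trivial group. The presheaf structure provides maps $BE\times\cZ(E)\to Z$, and hence maps $\cZ(E)\to Z^{BE}$.

We claim that these identify the completion of $\cZ(E)$ with $Z_E$. As functors of a finite cell complex $\cZ$ over $\cB_n$, both sides preserve finite colimits, by (P2). So we may assume that $\cZ$ is represented by $BE'$. In that case $BE'\to BU(n)$ comes from a faithful representation, so its composite with a map $BE\to BE'$ is finite precisely when $E\to E'$ is injective. Both sides are then $\Map_{\cO}(BE,BE')$.

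We conclude that $Z_E$ is nonempty with $\widetilde H^{\leq N}(Z_E)=0$, and Lemma~\ref{lem:hurewicz}(2) finishes the proof.
\end{proof}

\begin{prop}\label{prop:bundle}
Every elementary complex $Y$ over a Noetherian $p$-profinite space $X$ admits a finite map to $BU(n)$ for some $n$.
\end{prop}

\begin{proof}
Choose $r$ and $N$ such that all cells $BE\times D^i$ of $Y$ satisfy $\rk E\leq r$ and $i\leq N$, and take $Z\to BU(n)$ as in Lemma~\ref{lem:universal}. We construct a map $Y\to Z$, one cell at a time, whose composite to $BU(n)$ is finite.

Suppose that this has been done on a subcomplex $Y^-$, and let $BE\times S^{i-1}\to Y^-$ be the next attaching map. For each point of $S^{i-1}$, the resulting map $BE\to Y^-$ is finite, because its composite to $X$ is. Hence its composite to $BU(n)$ is finite. So the adjoint map $S^{i-1}\to Z^{BE}$ lands in $Z_E$, where it extends over $D^i$. This extends our map over the new cell. The new cell is finite over $BU(n)$, so the extended map is finite by the Mayer--Vietoris sequence.
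\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Every Noetherian $p$-profinite space $X$ has property \textup{(Reg)}. In particular, if $X$ is a nonempty space with Noetherian mod $p$ cohomology, then $\reg H^*(\omega_X)=0$, and $H^{j,-j}_{\fm}(H^*\omega_X)$ has a basis indexed by the $j$-islands of $X$.
\end{thm}

\begin{proof}
By Propositions~\ref{prop:bundle} and~\ref{prop:unitary}, every elementary complex over $X$ has property (Reg). Hence so does $X$, by Corollary~\ref{cor:reduction}. If $X$ is nonempty, then an object of $\cR(X)$ of maximal rank lies in an island, so the regularity is exactly zero.
\end{proof}

For connected $X$, recall from \cite{DGI} and \cite[Sec.~4]{BHV} that $R=C^*(X)$ satisfies \emph{Gorenstein duality with shift $\nu$} if there is an equivalence of $R$-modules $\Gamma R\simeq\Sigma^\nu R^\vee$. This holds whenever $R$ is absolute Gorenstein with shift $\nu$ in the sense of \cite{BHV}.

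\begin{cor}\label{cor:gorenstein}
Suppose that $H^*(X)$ is Noetherian and that $C^*(X)$ satisfies Gorenstein duality with shift $\nu$. Then $\reg H^*(X)=-\nu$, and the dimension of $H^{j,-j-\nu}_{\fm}(H^*(X))$ is the number of $j$-islands of $X$.
\end{cor}

\begin{proof}
The hypothesis gives $\omega_X\simeq\Sigma^{-\nu}C^*(X)$, so that $\cH^{i,j}(X)\cong H^{i,j-\nu}_{\fm}(H^*(X))$. Now apply Theorem~\ref{thm:main}.
\end{proof}

For example, the cochains on the classifying space of a $p$-compact group of dimension $w$ satisfy Gorenstein duality with shift $w$ \cite[Sec.~10]{DGI}, so their cohomology ring has regularity $-w$. As in \cite{Sy}, the corollary yields degree bounds. If $H^*(X)$ is finite over a polynomial subring on generators of degrees $d_1,\dots,d_r$, then it is generated as a module over that subring in degrees at most $-\nu+\sum_i(d_i-1)$.

\begin{rem}
Let $f\colon Q\to C^*(X)$ be a map of coconnective Noetherian $k$-algebras. Suppose that $C^*(X)$ is a compact $Q$-module and that $Q$ satisfies Gorenstein duality with shift $\nu$. Then the relative dualizing module $\omega_f=\Hom_Q(C^*(X),Q)$ of \cite{BHV} is equivalent to $\Sigma^\nu\omega_X$, because $\Gamma C^*(X)\simeq C^*(X)\otimes_Q\Gamma Q$. Hence $\reg H^*(\omega_f)=-\nu$, whether or not $\omega_f$ is invertible.
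\end{rem}

\begin{rem}\label{rem:graph}
Without the Gorenstein hypothesis, the regularity of $H^*(X)$ is not bounded in terms of the top degree of $H^*\Gamma C^*(X)$. Take $p=2$, and let $E_1,\dots,E_m\leq E$ be the kernels of distinct nonzero linear forms $\ell_1,\dots,\ell_m$. Let $X$ be the Borel construction on the unreduced suspension of $\coprod_iE/E_i$. Since this suspension is a graph, $H^n\Gamma C^*(X)=0$ for $n>1$. On the other hand, the Mayer--Vietoris sequence shows that the ideal $(\ell_1\cdots\ell_m)$ is an $H^*(BE)$-module summand of $H^*(X)$. Hence $\reg H^*(X)\geq m$.
\end{rem}

\section{Finite groups and finite group schemes}

We finish by returning to the two remaining questions from the introduction. Both have a negative answer.

\subsection{The strong regularity conjecture}

Let $G$ be a finite group. Then $C^*(BG)$ satisfies Gorenstein duality with shift $0$ \cite{DGI}. Moreover, $\cR(BG)$ is equivalent to Quillen's category \cite{La}. Its objects are the elementary abelian $p$-subgroups of $G$, and its morphisms are generated by inclusions and conjugations.

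\begin{thm}\label{thm:strong}
For every finite group $G$, the dimension of $H^{j,-j}_{\fm}(H^*(G))$ is the number of $j$-islands in Quillen's category. Hence a group of $p$-rank $r$ satisfies \textup{(SR)} if and only if it has no $j$-island with $j<r$. For every prime $p$ there is a group of order $p^8$ and $p$-rank at least $6$ with
\[
H^{5,-5}_{\fm}(H^*(G))\neq0.
\]
\end{thm}

\begin{proof}
The first two statements follow from Corollary~\ref{cor:gorenstein}. For the third, let $F=\F_{p^3}$ and let $A\subset F$ be an $\F_p$-subspace of dimension $2$. Consider the group
\[
G=\left\{\begin{pmatrix}1&x&z\\0&1&y\\0&0&1\end{pmatrix}\ \middle|\ x\in A,\ y,z\in F\right\}
\]
of order $p^8$. The elements with coordinates $(x,y,z)$ and $(x',y',z')$ commute if and only if $xy'=x'y$. The subgroup $\{x=0\}$ is elementary abelian of rank $6$, and $E=\{y=0\}$ is a normal elementary abelian subgroup of rank $5$.

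Every subgroup of $E$ of rank at least $4$ contains an element $(x,0,z)$ with $x\neq0$, and the centralizer of such an element is $E$. So every elementary abelian subgroup that contains such a subgroup lies in $E$. Since $E$ is normal, the subgroups of $E$ of rank at least $4$ form a connected component of the part of Quillen's category in ranks at least $4$. This component is a $5$-island.
\end{proof}

For $p=2$ this group has order $256$. By the computations of Green and King \cite{GK}, no smaller group violates (SR). Since local cohomology commutes with field extensions, the theorem holds with coefficients in any field of characteristic $p$.

\subsection{Finite group schemes}\label{ssec:schemes}

In this subsection $k$ is any field of characteristic $2$. Let $\bG$ be a unipotent finite group scheme over $k$. Its group algebra is a local Frobenius algebra, so the endomorphism ring spectrum of the trivial module satisfies Gorenstein duality with shift $0$ \cite[Secs.~8 and~9]{DGI}. Nevertheless, its coefficient ring $H^*(\bG,k)$ can be as irregular as an arbitrary ideal of quadrics.

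\begin{prop}\label{prop:quadrics}
Let $S=k[x_1,\dots,x_n]$ with $|x_i|=1$, and let $I\subseteq S$ be the ideal generated by quadrics $q_1,\dots,q_m$. Then there is a unipotent finite group scheme $\bG$ of order $2^{n+m}$ with
\[
\reg H^*(\bG,k)\geq\reg(S/I)-m.
\]
\end{prop}

\begin{proof}
Let $q\colon k^n\to k^m$ be the quadratic map with components $q_i$. Give $\fg=k^n\oplus k^m$ the $2$-operation $(v,w)^{[2]}=(0,q(v))$, and define the bracket to be its polarization. This is a restricted Lie algebra with nilpotent $2$-operation. Let $\bG$ be the corresponding unipotent group scheme of height one. Its group algebra is the restricted enveloping algebra $u(\fg)$, of dimension $2^{n+m}$.

The algebra $u(\fg)$ is a nonhomogeneous Koszul algebra whose associated graded algebra is exterior. By Priddy's theorem \cite{Pr}, $H^*(\bG,k)$ is therefore the cohomology of the symmetric algebra on $\fg^*$, placed in degree $1$, with differential dual to the $2$-operation. Explicitly, this is the differential graded algebra
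\[
S[w_1,\dots,w_m],\qquad dx_i=0,\quad dw_i=q_i.
\]
Since $d(w_i^2)=0$, it is a complex of finitely generated modules over $P=S[w_1^2,\dots,w_m^2]$. As such, it is the tensor product of $k[w_1^2,\dots,w_m^2]$ with the Koszul complex of $q_1,\dots,q_m$ over $S$.

Hence $H^*(\bG,k)$ is finite over $P$, and it has $(S/I)\otimes k[w_1^2,\dots,w_m^2]$ as a $P$-module summand. A polynomial ring on one generator of degree $2$ has regularity $-1$. By the K\"unneth formula for local cohomology, this summand thus has regularity $\reg(S/I)-m$.
\end{proof}

\begin{thm}\label{thm:schemes}
There is a constant $C$ such that for every $t\geq1$ there is a unipotent finite group scheme $\bG$ over $k$, of order at most $2^{Ct}$, with $\reg H^*(\bG,k)\geq2^{2^t}-Ct$. In particular, \textup{(R)} fails for finite group schemes.
\end{thm}

\begin{proof}
Koh \cite{Ko} constructed, over any field, ideals generated by $O(t)$ quadrics and one linear form in $O(t)$ variables that have a minimal first syzygy of degree at least $2^{2^t}$; see also \cite[Sec.~1]{MP}. The corresponding quotient ring has regularity at least $2^{2^t}-2$. Eliminating the linear form does not change this ring, so Proposition~\ref{prop:quadrics} applies.
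\end{proof}

This construction depends on the $2$-operation being quadratic, and we do not know what happens at other primes.

\begin{quest}
Is there a finite group scheme over a field of odd characteristic whose cohomology ring has positive regularity?
\end{quest}

\begin{thebibliography}{DDSWY}

\bibitem[AFP]{AFP} C.~Allday, M.~Franz, and V.~Puppe, \emph{Equivariant cohomology, syzygies and orbit structure}, Trans. Amer. Math. Soc. \textbf{366} (2014).

\bibitem[BCHV]{BCHV} T.~Barthel, N.~Castellana, D.~Heard, and G.~Valenzuela, \emph{On stratification for spaces with Noetherian mod $p$ cohomology}, arXiv:1904.12841.

\bibitem[BHV]{BHV} T.~Barthel, D.~Heard, and G.~Valenzuela, \emph{Local duality for structured ring spectra}, J. Pure Appl. Algebra \textbf{222} (2018).

\bibitem[Be]{Be} D.~J. Benson, \emph{Dickson invariants, regularity and computation in group cohomology}, Illinois J. Math. \textbf{48} (2004).

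\bibitem[BGS]{BGS} D.~J. Benson, J.~P.~C. Greenlees, and S.~Shamir, \emph{Complete intersections and mod $p$ cochains}, arXiv:1104.4244.

\bibitem[BH]{BH} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.

\bibitem[Ca]{Ca} J.~C. Cameron, \emph{On the Duflot filtration for equivariant cohomology rings and applications to group cohomology}, preprint.

\bibitem[DDSWY]{DDSWY} X.~Dai, W.~Deng, Y.~Shi, T.~Wu, and Y.~Yang, \emph{An exact counterexample to Carlson's associated-prime depth conjecture from a group of order 128}, arXiv:2607.23732.

\bibitem[Du]{Du} J.~Duflot, \emph{Smooth toral actions}, Topology \textbf{22} (1983).

\bibitem[DGI]{DGI} W.~G. Dwyer, J.~P.~C. Greenlees, and S.~Iyengar, \emph{Duality in algebra and topology}, Adv. Math. \textbf{200} (2006).

\bibitem[GK]{GK} D.~J. Green and S.~A. King, \emph{The computation of the cohomology rings of all groups of order 128}, J. Algebra \textbf{325} (2011).

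\bibitem[Gr]{Gr} J.~P.~C. Greenlees, \emph{Commutative algebra in group cohomology}, J. Pure Appl. Algebra \textbf{98} (1995).

\bibitem[He]{He} H.-W. Henn, \emph{Commutative algebra of unstable $K$-modules, Lannes' $T$-functor and equivariant mod-$p$ cohomology}, J. Reine Angew. Math. \textbf{478} (1996).

\bibitem[HLS]{HLS} H.-W. Henn, J.~Lannes, and L.~Schwartz, \emph{Localizations of unstable $A$-modules and equivariant mod $p$ cohomology}, Math. Ann. \textbf{301} (1995).

\bibitem[Ko]{Ko} J.~Koh, \emph{Ideals generated by quadrics exhibiting double exponential degrees}, J. Algebra \textbf{200} (1998).

\bibitem[La]{La} J.~Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{75} (1992).

\bibitem[LO]{LO} W.~L\"uck and B.~Oliver, \emph{The completion theorem in $K$-theory for proper actions of a discrete group}, Topology \textbf{40} (2001).

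\bibitem[Lu]{Lu} J.~Lurie, \emph{Derived algebraic geometry XIII: Rational and $p$-adic homotopy theory}, 2011.

\bibitem[MP]{MP} J.~McCullough and I.~Peeva, \emph{Counterexamples to the Eisenbud--Goto regularity conjecture}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[Mo]{Mo} F.~Morel, \emph{Ensembles simpliciaux profinis et interpr\'etation g\'eom\'etrique du foncteur $T$}, Bull. Soc. Math. France \textbf{124} (1996).

\bibitem[Pa]{Pa} J.~Pardon, \emph{Enough vector bundles on orbispaces}, Compos. Math. \textbf{158} (2022).

\bibitem[Pr]{Pr} S.~B. Priddy, \emph{Koszul resolutions}, Trans. Amer. Math. Soc. \textbf{152} (1970).

\bibitem[Re]{Re} D.~L. Rector, \emph{Noetherian cohomology rings and finite loop spaces with torsion}, J. Pure Appl. Algebra \textbf{32} (1984).

\bibitem[Sy]{Sy} P.~Symonds, \emph{On the Castelnuovo--Mumford regularity of the cohomology ring of a group}, J. Amer. Math. Soc. \textbf{23} (2010).

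\end{thebibliography}

\end{document}
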